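# Sharp constants for the adversarial multi-armed bandit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the leading constant of the minimax regret in the $K$-armed bandit game against an adaptive adversary, for many arms and a long horizon $T$. The minimax expected regret is $(1+o(1))\sqrt{\tfrac12KT\log K}$, and the minimax pseudo-regret is $(1+o(1))\sqrt{KT}$. We also find the sharp high-probability bound. Against oblivious adversaries we show that the constant in front of $\sqrt{KT}$ lies between $1/2$ and $1/\sqrt2$. Hence oblivious adversaries are strictly weaker than adaptive ones, even for pseudo-regret.

## 1. The problem and the results

In each round $t\le T$, an adversary chooses $r_t\in[0,1]^K$. Simultaneously the learner chooses an arm $A_t$, and then sees only $r_{t,A_t}$. Both may randomize. An *adaptive* adversary may use the past actions, while an *oblivious* one fixes all rewards in advance. Put

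$$\mathrm{Reg}(i)=\sum_t(r_{t,i}-r_{t,A_t}),\qquad \mathrm{Reg}=\max_i\mathrm{Reg}(i).$$

We study four minimax quantities.

- $\mathsf R=\inf\sup\mathbb E\,\mathrm{Reg}$, over learners and adaptive adversaries.
- $\mathsf R_\delta$ is the infimum of all $x$ such that some learner has $\mathbb P(\mathrm{Reg}>x)\le\delta$ against every adaptive adversary.
- $\overline{\mathsf R}=\inf\sup\max_i\mathbb E\,\mathrm{Reg}(i)$ is the pseudo-regret against adaptive adversaries.
- $\mathsf R^{\rm obl}$ is the minimax expected regret against oblivious adversaries.

### Previous results

With full information, the sharp value $\sqrt{\tfrac12T\log K}$ has been known since the 1990s [4]. For bandits, to my knowledge, only the orders of magnitude were known.

- Auer, Cesa-Bianchi, Freund and Schapire [2] proved $\mathsf R^{\rm obl}\ge\sqrt{KT}/20$. The constant is about $0.136$ in [5, Theorem 6.11].
- Audibert and Bubeck [1] proved $\overline{\mathsf R}=O(\sqrt{KT})$. The best constant is $\mathsf R^{\rm obl}\le\sqrt{2KT}$, due to Lattimore and Szepesvári [9]. Zimmert and Lattimore [12] obtained $\sqrt{2KT}+48K$ by a mirror-descent argument that also applies to $\overline{\mathsf R}$.
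- The best leading term for $\mathsf R_\delta$ is $2\sqrt{2KT\log(K/\delta)}$, due to Neu [11].
- Gerchinovitz and Lattimore [6] proved $\mathsf R_\delta=\Omega(\sqrt{KT\log(1/\delta)})$. In 2026, Bacchiocchi, Cesari and Colomboni [3] showed that the $\log K$ is also necessary, up to a universal constant.

### New results

**Theorem 1.** If $K\to\infty$ and $T/(K\log K)\to\infty$, then
$$\mathsf R=(1+o(1))\sqrt{\tfrac12KT\log K}.$$
If $\delta\in(0,\frac12]$ is allowed to vary, $K\to\infty$ and $T/(K\log(K/\delta))\to\infty$, then
$$\mathsf R_\delta=(1+o(1))\sqrt{\tfrac12KT\log(K/\delta)}.$$

So bandit feedback multiplies the value of the game by asymptotically exactly $\sqrt K$. The upper bound improves [11] by a factor of 4.

**Theorem 2.** If $K\to\infty$ and $T/K\to\infty$, then $\overline{\mathsf R}=(1+o(1))\sqrt{KT}$.

**Theorem 3.** If $K\to\infty$ and $T/K\to\infty$, then
$$\big(\tfrac12-o(1)\big)\sqrt{KT}\le\mathsf R^{\rm obl}\le\big(\tfrac1{\sqrt2}+o(1)\big)\sqrt{KT}.$$

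Theorem 3 halves the bound of [9, 12] and reduces a gap of about 10 to $\sqrt2$. I do not determine the exact oblivious constant.

### Method

The approach comes from the work of Liang, Liang and Young [10] on optimal reinsurance. They solve the diffusion approximation of a controlled jump process explicitly, and perturb the solution into super- and subsolutions for the jump process itself. Their upper bound is an exponential (Lundberg) bound whose control is optimized pointwise.

Theorem 1 uses a pointwise optimized Lundberg bound. Theorem 2 perturbs an explicit diffusion solution in both directions. In Theorem 3 each arm carries a surplus process, whose law we compare with an exponential supersolution. PDE methods were applied to the symmetric two-armed bandit in [7].

## 2. Preliminaries

From now on we use the rewards $x_{t,i}=2r_{t,i}-1\in[-1,1]$. **This doubles all regrets.** A *sign* is a $\pm1$-valued random variable.

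We use the potential of the INF forecaster [1]. For $c>0$ and $G\in\mathbb R^n$ let

$$\Phi_c(G)=\min_{\lambda>\max G}\Big\{\lambda+\sum_i\frac c{\lambda-G_i}\Big\}.$$

At the minimizer put $y_i=\lambda-G_i$. Then $p_i=c/y_i^2$ is a probability vector, which we call the *weights* of $\Phi_c(G)$. We have

$$\Phi_c(G)\ge\max G,\qquad \Phi_c(0)=2\sqrt{nc},\qquad \sum_i1/y_i\le\sqrt{n/c}.$$

If $g_i<y_i$ for all $i$, then keeping the same $\lambda$ gives

$$\Phi_{c'}(G+g)\le\lambda+\frac{c'}c\sum_i\Big[\frac c{y_i}+p_ig_i+\frac{p_ig_i^2}{y_i-g_i}\Big].\tag{1}$$

In the lower bounds, $\mathcal F_t$ is generated by the learner's internal randomness and its first $t$ observations. Posteriors of hidden variables depend only on the past actions and observed rewards, so an adaptive adversary can compute them. We also use the data-processing bound

$$\mathrm{KL}(P\|Q)\ge P(E)\log\frac1{Q(E)}-h_2(P(E)),\tag{2}$$

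where $h_2\le\log2$ is the binary entropy.

## 3. Proof of Theorem 1

### 3.1 Upper bound

Optimistically biased estimators appear in [1, 2, 11]. The following one attains the Gaussian value of the bias at every sampling probability.

**Lemma 4.** Let $\gamma>0$. Suppose a reward $x\in[-1,1]$ is observed on an event $S$ of known probability $p>0$. There is an estimator $g$ such that

- (a) $\mathbb E\,e^{\gamma(x-g)}\le1$;
- (b) $p(\mathbb Eg-x)\le\gamma/2$;
- (c) $|g|\le1+2\cdot\mathbf 1_S/p$, and $g\le1$ if $p\le\gamma/4$.

*Proof.* Put $s=\gamma/p$. Let $v=2s/(e^{2s}-1)$ if $p>\gamma/4$, and $v=1$ otherwise. In both cases $1-s\le v\le1$. Define

$$\beta=1-\frac{1-v}s\in[0,1],\qquad w=v+s(1-x),\qquad g=\beta-\frac{\mathbf 1_S}\gamma\log w.$$

Since $p(w-1)=\gamma(\beta-x)$,

$$\mathbb Ee^{\gamma(x-g)}=e^{\gamma(x-\beta)}\big(1+\gamma(\beta-x)\big)\le1,\qquad \mathbb Eg-x=\frac{w-1-\log w}s.$$

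The interval $[v,v+2s]$ contains $w$ and $1$, and its endpoints have ratio at most $e^{2s}$. So $|\log w|\le2s$, which gives the first part of (c).

If $p\le\gamma/4$, then $g\le1$, and (b) follows from $\mathbb Eg-x\le2$.

Otherwise $v+2s=ve^{2s}$. The convex function $w-1-\log w$ then takes the same value at both endpoints, namely

$$(s\coth s-1)+\log\frac{\sinh s}s\le\frac{s^2}3+\frac{s^2}6.$$

This gives (b). ∎

The learner plays the weights of $\Phi_T(G)$, where $G$ is the sum of the past estimates from Lemma 4. Take $\gamma=\sqrt{2\Lambda/(KT)}$, where $\Lambda=\log K$ for the expected regret and $\Lambda=\log(2K/\delta)$ for $\mathsf R_\delta$.

Eventually $\gamma T\ge144$. Then (c) gives $g_i\le y_i/2$, because $y_i=\sqrt{T/p_i}$. Put

$$\Delta_t=\sum_ip_ig_i+\sum_i\frac{p_ig_i^2}{y_i-g_i}-x_{t,A_t}.$$

We have $g_i^2/(y_i-g_i)\le\min(|g_i|,2g_i^2/y_i)$. By (c), $\sum_i p_i|g_i|\le3$ and $p_i\mathbb Eg_i^2\le10$. Hence $|\Delta_t|\le7$, and by (b) the conditional mean of $\Delta_t$ is at most $K\gamma/2+20\sqrt{K/T}$. By (1),

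$$\mathrm{Reg}\le\max_i\sum_t(x_{t,i}-g_{t,i})+2\sqrt{KT}+\sum_t\Delta_t.$$

By (a), the process $\sum_i\exp\big(\gamma\sum_{s\le t}(x_{s,i}-g_{s,i})\big)$ is a supermartingale started at $K$. Jensen's inequality gives

$$\mathbb E\,\mathrm{Reg}\le\sqrt{2KT\log K}+22\sqrt{KT}.$$

With the second choice of $\Lambda$, the inequalities of Markov and Azuma–Hoeffding give, with probability at least $1-\delta$,

$$\mathrm{Reg}\le\sqrt{2KT\log(2K/\delta)}+22\sqrt{KT}+7\sqrt{2T\log(2/\delta)}.$$

These are the claimed upper bounds.

### 3.2 Lower bound

The adversary gives each arm a hidden quality, and recentres it so that the learner sees only fair coins. Kyle's insider [8] conceals information in the same way.

Fix $\varepsilon\in(0,\frac1{10})$. Let $\Lambda=\log(K/\delta)$, where we also allow $\delta=1$. Put

$$v=\frac K{\varepsilon T},\qquad b=\frac{4\sqrt v}{\varepsilon^2},\qquad s=(1-2\varepsilon)\sqrt{\frac{2K\Lambda}T}.$$

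Then $s\to0$ and $b/s\to0$.

Draw independent $\xi_1,\dots,\xi_K\sim N(0,v)$. Let $m_{t,i}$ be the unique solution of
$$\mathbb E[\tanh(\xi_i-m_{t,i})\mid\mathcal F_{t-1}]=0.$$
The rewards $x_{t,i}$ are conditionally independent signs with means $\tanh(\xi_i-m_{t,i})$. The learner's own rewards are therefore independent fair signs.

An observation $X$ of arm $i$ has likelihood $e^{X(\xi_i-m_{t,i})}/(2\cosh(\xi_i-m_{t,i}))$. So, given $\mathcal F_T$, the $\xi_i$ are independent, and their densities satisfy

$$(\log f_i)''\ge-(1/v+N_i),\tag{3}$$

where $N_i$ is the number of plays of arm $i$.

Let $M_{t,i}=\mathbb E[\,|\xi_i|\mid\mathcal F_t]$. Since $\tanh$ is 1-Lipschitz, $|\tanh m_{t,i}|\le M_{t-1,i}$. Call arm $i$ *good* if
$$N_i\le(1+\varepsilon)T/K\quad\text{and}\quad\max_{t\le T}M_{t,i}\le b.$$
At least $\varepsilon K/2$ arms meet the first condition. By Doob's inequality, each arm fails the second with probability at most $\varepsilon^2/4$. So with probability at least $1-\varepsilon$ there are at least $\varepsilon K/4$ good arms.

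Condition on $\mathcal F_T$ and let $i$ be good. By (3) and $\int f_i'=0$,

$$\mathrm{KL}\big(f_i(\cdot-s)\,\|\,f_i\big)\le(1+2\varepsilon)\frac TK\cdot\frac{s^2}2\le(1-2\varepsilon)\Lambda.$$

Under $f_i(\cdot-s)$, the event $E_i=\{\xi_i\ge s-b/\varepsilon\}$ has probability at least $1-\varepsilon$, by Markov's inequality. By (2),
$$\mathbb P(E_i\mid\mathcal F_T)\ge\tfrac14e^{-(1-\varepsilon)\Lambda}.$$
On $E_i$, the mean of arm $i$ in every round is at least $\tanh(s-b/\varepsilon-\operatorname{artanh}b)$, which eventually exceeds $(1-\varepsilon)s$.

By Azuma–Hoeffding, two further statements hold outside an event of probability $(K+1)e^{-\varepsilon^2s^2T/2}=o(\delta)$. The learner earns at most $\varepsilon sT$, and no arm falls more than $\varepsilon sT$ below the sum of its means. The $E_i$ are conditionally independent, so

$$\mathbb P\big(\mathrm{Reg}\ge(1-3\varepsilon)sT\big)\ge(1-\varepsilon)(1-e^{-\omega\delta})-o(\delta),\qquad\omega=\frac{\varepsilon e^{\varepsilon\Lambda}}{16}\to\infty.$$

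For $\delta\le\frac12$, concavity gives $1-e^{-\omega\delta}\ge2\delta(1-e^{-\omega/2})$. So the right side eventually exceeds $\delta$.

For $\delta=1$ the right side tends to $1-\varepsilon$. The negative part of $\mathrm{Reg}$ has mean at most
$$\mathbb E|\mathrm{Reg}(1)|\le2T\sqrt v+2\sqrt T=o(sT).$$
Since $sT=(1-2\varepsilon)\sqrt{2KT\Lambda}$, letting $\varepsilon\to0$ proves both lower bounds. ∎

## 4. Proof of Theorem 2

As motivation only, the diffusion approximation with $c$ rounds left is $\partial_cU=\frac12\sum_i\partial_{ii}U/\partial_iU$. The one-arm version has the explicit solution $c/(\lambda-G)$. This suggests $\Phi_c$ as a supersolution, with $c$ *decreasing* in time. It also suggests the dual function $2\sqrt c\sum_i\sqrt{p_i}$ as a subsolution.

### 4.1 Upper bound

In round $t$, play the weights of $\Phi_c(G)$ with $c=T-t+1+4K$. Add to $G$ the following unbiased estimates, which are centred as in [12]:

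$$g_i=\begin{cases}x_{t,i}\mathbf 1\{A_t=i\}/p_i,& y_i\le c/2,\\[2pt] 1-(1-x_{t,i})\mathbf 1\{A_t=i\}/p_i,& y_i>c/2.\end{cases}$$

In the first case $|g_i|\le y_i^2/c\le y_i/2$, so
$$\mathbb E\frac{p_ig_i^2}{y_i-g_i}\le\frac1{y_i(1-y_i/c)}\le\frac1{y_i}+\frac2c.$$
In the second case $g_i\le1\le y_i/2$ and $p_i\mathbb Eg_i^2\le5$, so the same expectation is at most $20/c$.

By (1), conditionally on the past,

$$\begin{aligned}\mathbb E\Phi_{c-1}(G+g)&\le\lambda+\Big(1-\frac1c\Big)\Big[\Big(1+\frac1c\Big)\sum_i\frac c{y_i}+\langle p,x_t\rangle+\frac{20K}c\Big]\\&\le\Phi_c(G)+\langle p,x_t\rangle+\frac{21K}c.\end{aligned}$$

Summing over $t$ gives, for every arm $i$,

$$\mathbb E\,\mathrm{Reg}(i)\le2\sqrt{K(T+4K)}+21K\log\Big(1+\frac T{4K}\Big)=(2+o(1))\sqrt{KT}.$$

### 4.2 Lower bound

Fix $\varepsilon\in(0,\frac12)$, draw an arm $i^*$ uniformly, and put $c_t=T+K-t$. In round $t$ write $c=c_t$, and let $p$ be the posterior of $i^*$ given $\mathcal F_{t-1}$. Set

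$$\mu_i=\min\{\varepsilon,(cp_i)^{-1/2}\},\qquad Z=\sum_i\sqrt{p_i}\le\sqrt K.$$

Arm $i$ pays a sign with mean $\mu_i$ if $i=i^*$, and with mean $-\mu_i$ otherwise.

Let $a=A_t$. We have $p_j\mu_j\ge\sqrt{p_j/c}-1/(4\varepsilon c)$ and $p_a\mu_a\le c^{-1/2}$. So the conditional expected regret to $i^*$ in this round is

$$\rho_t=\sum_jp_j\mu_j+(1-2p_a)\mu_a\ge\frac Z{\sqrt c}+\mu_a-\frac K{4\varepsilon c}-\frac2{\sqrt c}.\tag{4}$$

Let $p'$ be the next posterior and $Z'=\sum_j\sqrt{p_j'}$. By Bayes' rule, $\mathbb E\sqrt{p_j'}$ is $\sqrt{p_j}$ times a Hellinger affinity: that between the law of the observation given $i^*=j$ and its predictive law. For signs with means $\alpha,\alpha'\in[-\varepsilon,\varepsilon]$, the affinity is

$$\cos\frac{\arcsin\alpha-\arcsin\alpha'}2\ge1-\frac{(\alpha-\alpha')^2}{8(1-\varepsilon^2)}.$$

The two means differ by $2(1-p_a)\mu_a$ for $j=a$, and by $2p_a\mu_a$ for $j\ne a$. Hence

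$$2(1-\varepsilon^2)(Z-\mathbb EZ')\le\mu_a^2\big(\sqrt{p_a}+Zp_a^2\big)\le\frac{\mu_a}{\sqrt c}+\frac{\sqrt K\,p_a}c.$$

Let $\Psi_t$ be $2\sqrt{c_t}$ times the value of $Z$ after round $t$. Using $2(\sqrt{c+1}-\sqrt c)\le c^{-1/2}$ and (4),

$$(1-\varepsilon^2)\big(\Psi_{t-1}-\mathbb E[\Psi_t\mid\mathcal F_{t-1}]\big)\le\rho_t+\frac K{4\varepsilon c_t}+\frac{2+\sqrt K\,p_{A_t}}{\sqrt{c_t}}.\tag{5}$$

It remains to bound $\mathbb Ep_{A_t}$. Bounding KL by $\chi^2$, the information about $i^*$ gained in round $t$ is at most $4p_a\mu_a^2/(1-\varepsilon^2)\le6/c_t$. Fano's inequality gives

$$\mathbb Ep_{A_t}=\mathbb P(A_t=i^*)\le\frac{\log2+6\log(c_0/c_t)}{\log K}.$$

Now sum (5). We have $\Psi_0\ge2\sqrt{KT}$, $\Psi_T\le2K$ and $\sum_t(1+\log(c_0/c_t))/\sqrt{c_t}=O(\sqrt T)$. Therefore

$$\mathbb E\,\mathrm{Reg}(i^*)\ge2(1-\varepsilon^2)\sqrt{KT}-O\Big(\frac K\varepsilon\log\frac TK+\frac{\sqrt{KT}}{\log K}\Big).$$

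Some fixed value of $i^*$ attains this bound, and it defines an adaptive adversary. Let $\varepsilon\to0$. ∎

## 5. Proof of Theorem 3

### 5.1 Lower bound

Fix $\varepsilon>0$. Let $c_t=(1+\varepsilon)T-t$ and $\mu_t=\frac12\sqrt{K/c_t}=o(1)$. Draw $i^*$ uniformly. The rewards are independent signs, with mean $\mu_t$ on arm $i^*$ and $-\mu_t$ elsewhere.

Let $\mathbb P_0$ be the law under which $i^*$ is still uniform but all means are $-\mu_t$. For the joint law of $i^*$, $A_t$ and the history before round $t$, the chain rule gives

$$\mathrm{KL}(\mathbb P_0\|\mathbb P)=\frac{2+o(1)}K\sum_{s<t}\mu_s^2\le\Big(\frac12+o(1)\Big)\log\frac{c_0}{c_t}.$$

Since $\mathbb P_0(A_t\ne i^*)=1-1/K$, inequality (2) gives $\mathbb P(A_t\ne i^*)\ge(1-o(1))\sqrt{c_t/c_0}$, uniformly in $t$. Hence

$$\mathbb E\,\mathrm{Reg}(i^*)=\sum_t2\mu_t\,\mathbb P(A_t\ne i^*)\ge(1-o(1))\sqrt{KT/(1+\varepsilon)}.$$

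Letting $\varepsilon\to0$ proves the lower bound.

### 5.2 Two tools for the upper bound

The reward table is now deterministic. Put

$$Y=\sqrt{KT},\qquad u=\sqrt{T/K},\qquad\theta=\sqrt2/Y.$$

We must achieve regret $(\sqrt2+o(1))Y$.

Each arm will carry a hidden surplus. The surplus collects the arm's rewards relative to a baseline, plus a premium of about $\theta/2$ per round, so its adjustment coefficient is $\theta$. An arm with a large surplus is promoted into a pool, which defines the baseline. The premiums cost $KT\theta/2=Y/\sqrt2$, and an arm gains about $1/\theta=Y/\sqrt2$ before promotion. The other components keep the sampling probabilities feasible and protect arms whose surplus is ruined.

**Lemma 5.** Suppose arms are added between rounds, at stopping times. In each round, with probability $\varepsilon$ independently of the past, an algorithm draws an arm $j$ from its distribution $q_t$. It then sees a variable in $[-1,1]$ with predictable mean $x_{t,j}$.

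There is such an algorithm with the following property. For an arm $i$ added after round $\tau$, and any stopping time $\sigma\le T$,

$$\mathbb E\sum_{\tau<t\le\sigma}\big(x_{t,i}-\langle q_t,x_t\rangle\big)\le8\,\mathbb E\sqrt{NT/\varepsilon},$$

where $N$ is the number of arms at time $\sigma$.

*Proof.* Use the weights of $\Phi_c$ with $c=T/\varepsilon$. On observing $X$ from arm $j$, add $-(1-X)/(\varepsilon q_{t,j})$ to $G_j$. The mean increment of $G_j$ is $x_{t,j}-1$. By (1), with $n$ arms present, the mean increment of $\Phi_c$ is at most
$$\langle q_t,x_t\rangle-1+4\sqrt{n/c}/\varepsilon.$$
The last terms sum to at most $4\sqrt{Nc}$.

Start the first arm at $0$. Start the $n$-th at $\lambda-\sqrt{nc}$, where $\lambda$ is the current minimizer. Each arm starts within $2\sqrt{nc}$ of the current potential. Each later arrival raises the potential by at most $\sqrt{c/n}$, and these amounts total at most $2\sqrt{Nc}$. Since $G_i\le\Phi_c(G)$ at time $\sigma$, the claim follows. ∎

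Fix $\varepsilon\in(0,\frac1{20})$, and then a large constant $\kappa$ depending only on $\varepsilon$. The symbols $O(\cdot)$ and $o(\cdot)$ may depend on both. Constants $C_\varepsilon$ do not depend on $\kappa$. All statements are for sufficiently large $K$ and $u$. Define

$$a=\kappa^{-6},\qquad\eta=\frac\kappa Y,\qquad z^*=\frac u{\varepsilon^2},$$
$$\pi(z)=\frac aK+\eta\min(z^+,z^*),\qquad\varphi(z)=-\int_0^z\frac{ds}{\pi(s)}.$$

An arm with surplus $z$ will be tested with probability $\pi(z)\le\pi_{\max}=(a+\kappa/\varepsilon^2)/K$. We take $\kappa$ so large that $a\le\varepsilon$ and

$$\theta|\varphi(z^*)|=\frac{\sqrt2}\kappa\log\Big(1+\frac{\kappa^7}{\varepsilon^2}\Big)\le\varepsilon.\tag{6}$$

Let $F=e^{-\theta\varphi}$, so that $F'=\theta F/\pi$. Let $\Gamma(z)=\int_{-\infty}^zF$ and $\nu(dz)=F'(z)\,dz$. We use two operations on a surplus.

- A *shift by $h$* adds $h$ to $\varphi(z)$.
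- A *jump with reward $x\in[-1,1]$* moves $z$ to the solution $z'=J_x(z)$ of $\Gamma(z')-xF(z')=\Gamma(z)$.

The jump is well defined. Indeed $\theta/\pi=O(1/u)$, so $\Gamma-xF$ is an increasing bijection from $\mathbb R$ to $(0,\infty)$.

**Lemma 6.**

- (a) A shift by $h$ maps $\nu$ to $e^{\theta h}\nu$.
- (b) Let $0\le w\le1/\pi_{\max}$. The kernel that applies $J_x$ with probability $w\pi(z)$, and otherwise stays put, maps $\nu$ to $(1-\theta wx)\nu$.
- (c) Uniformly in $x$ and $z$, $\;0\le J_x(z)-z-x\le(1+o(1))\dfrac\theta{2\pi(z)}=O(1/u)$.

*Proof.* (a) In the coordinate $\varphi$, the measure $\nu$ has density $\theta e^{-\theta\varphi}$.

(b) The mass that moves has distribution function $w\theta\Gamma$ before the jump, and $w\theta(\Gamma-xF)$ after it.

(c) Put $e=z'-z$. Then $x=\int_z^{z'}F(s)/F(z')\,ds$. Since $(\log F)'=O(1/u)$, we get $|e|\le2$. Since $\eta/\pi=O(1/u)$, we have $(\log F)'=(1+o(1))\theta/\pi(z)$ between $z$ and $z'$. Thus $x=e-(1+o(1))\theta e^2/(2\pi(z))$. This implies $e^2\le1+o(1)$, and (c) follows. ∎

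### 5.3 The algorithm

We run two copies of Lemma 5.

- The *guard* contains all $K$ arms. We treat it as an extra arm $0$, with mean reward $x_{t,0}$.
- The *pool* starts with arm $0$ and receives each promoted arm. Its mean reward is $m_t$.

Each unpromoted arm $j$ has three variables.

- A *surplus* $z_j$. Initially the $\varphi(z_j)$ are independent exponentials of rate $\theta$, so $z_j\le0$. If $z_j\le-\varepsilon u$ initially or at the end of a round, the surplus is *ruined* and frozen. Until then it is *open*.
- A *balance* $k_j$, initially $0$.
- A *booking* $\bar\pi_j$, initially $a/K$.

There is also a counter $\hat P$, initially $a$. Put
$$d=\frac\varepsilon{\eta K\pi_{\max}},\qquad B=\Big\lfloor\frac{\varepsilon d}{8K}\Big\rfloor.$$
Then $d$ is a constant multiple of $Y$, and $1\le u/B\le C_\varepsilon\kappa^2$.

At the start of round $t$, set the *tax* $h_t=(8+1/\varepsilon)\mathbf 1\{\hat P>1-7\varepsilon\}$. Then choose exactly one of the following slots.

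1. **Guard** (probability $\varepsilon$). Play and update the guard.
2. **Pool** (probability $\varepsilon$). Play and update the pool. Let $b_t$ be the observed reward divided by $\varepsilon$. In all other slots $b_t=0$.
3. **Backup $j$** (probability $\varepsilon/K$ for each $j$). If $j$ is unpromoted, inject one unit into $k_j$ with probability $1/u$. If $j$ is promoted or $k_j=0$, play the pool. Otherwise play $j$ or the pool according to a fair coin, and add a random sign to $k_j$. The mean of this sign is the observed reward if the coin chose $j$, and minus the observed reward if it chose the pool. If now $k_j\ge B$, reset it to $0$ and call this a *payout*.
4. **Test $j$** (probability $\pi(z_j)$ for each open surplus). Play $j$ and replace $z_j$ by $J_{x_{t,j}}(z_j)$.
5. **Idle** (the remaining probability). Play the pool.

The guard and the pool are updated only in their own slots. The round ends with three operations.

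- **Shift.** Shift every open surplus by $b_t+h_t$.
- **Tick.** Arm $j$ *ticks* if $\varphi(z_j)$ differs by at least $d$ from its value at the previous tick, or at the start. Its booking is then reset to $\pi(z_j)$. With probability $K^{-1/2}$ the tick is *reported*, and $\sqrt K$ times the change in booking is added to $\hat P$.
- **Promote.** Arm $j$ is promoted if $z_j\ge z^*$, or it has had $\lceil z^*/B\rceil$ payouts, or its tick was reported. Its booking is subtracted from $\hat P$, and its variables are discarded.

Let $\sigma$ be the first round after which $|\hat P-\sum_j\bar\pi_j|>\varepsilon$, or $T$ if there is none. After $\sigma$, run a fresh copy of Lemma 5 on all arms, with feedback in every round.

### 5.4 Analysis

Fix an arm $i$, and let $\tau\le\infty$ be its promotion round. Put

$$D_t=\sum_{s\le t}(x_{s,i}-m_s),\qquad L_t=\sum_{s\le t}h_s,\qquad W_t=D_t-L_t.$$

**Step 1: the probabilities are feasible.** Let $P=\sum_j\pi(z_j)$, summed over unpromoted arms. Since $|d\pi/d\varphi|\le\eta\pi_{\max}$, each booking is within $\varepsilon/K$ of $\pi(z_j)$. So $|P-\hat P|\le2\varepsilon$ at the start of each round $t\le\sigma$.

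If $h_t=0$, then $P\le1-5\varepsilon$, and the round increases $P$ by $o(1)$.

If $h_t>0$, then $P\ge1-9\varepsilon$, so $\eta\sum_jz_j^+\ge1-10\varepsilon\ge\frac12$. The jump adds at most $2\eta$ to this quantity. The shift, which is by at least $8$, multiplies it by at most $1-7\eta$. So $P$ does not increase.

Hence $P\le1-4\varepsilon$ throughout. In taxed rounds, the tests have total probability at least $1-10\varepsilon$.

**Step 2: decoupling arm $i$.** Consider a *shadow run* in which arm $i$ is never tested, receives no injections and is never promoted. In each backup slot of $i$, we still generate the sign that a positive balance would receive. Let $V_t$ be the sum of these signs. The shadow run ignores the rule $\sigma$. It stops only at time $T$, or when its test probabilities sum to more than $1-4\varepsilon$.

Let $\iota_t\ge\varepsilon$ be its idle probability, and put $w_t=\mathbf 1\{\text{round }t\text{ is idle}\}/\iota_t$.

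Given the whole shadow run, generate the variables of arm $i$ using fresh randomness, testing it with probability $w_t\pi(z_i)$. Through round $\tau\wedge\sigma$, this produces the law of the true run. The reason is that, before promotion, the variables of arm $i$ do not affect the guard, the pool, the counter or any other arm. They do not affect the rewards either, **because the adversary is oblivious**.

**Step 3: the backup limits all gains.** A *rise* is a time interval over which $V$ increases by at least $2B$. Let $n$ be the maximal number of disjoint rises in $[0,\tau\wedge\sigma]$.

Condition on the shadow run, and select disjoint rises greedily by earliest endpoint. In a rise starting at level $v$, mark the $B$ steps at which $V$ leaves the levels $v,\dots,v+B-1$ for the last time. An injection at a marked step forces a payout within that rise.

These injection events are independent across rises. Each has probability $1-(1-1/u)^B\ge B/(2u)$, and $\lceil z^*/B\rceil$ of them force promotion. So $n$ is dominated by a sum of $\lceil z^*/B\rceil$ geometric variables, and $\|n\|_2\le C_\varepsilon(u/B)^2$.

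The process $(2K/\varepsilon)V_t-D_t$ is a martingale with variance at most $4Y^2/\varepsilon$. No increase of $V$ within $[0,\tau\wedge\sigma]$ exceeds $2B(n+1)$. Let $H$ be the largest increase of $D$ over a subinterval of $[0,\tau\wedge\sigma]$. By Doob's inequality,

$$\|H\|_2\le C_\varepsilon(u/B)Y\le C_\varepsilon\kappa^2Y.\tag{7}$$

**Step 4: the counter is accurate.** While $z_i$ is open, Lemma 6(c) shows that the increment of $\varphi(z_i)$ is

$$b_t+h_t-\mathbf 1\{i\text{ tested}\}\,\frac{x_{t,i}+O(1/u)}{\pi(z_i)}.$$

Its conditional mean is $m_t+h_t-x_{t,i}+O(1/u)$. Its size and its conditional variance are $O(K)$. Consider
$$U_t=\varphi(z_i)+(2K/\varepsilon)V_t-L_t,$$
stopped at ruin or at $\tau\wedge\sigma$. Then $U_t-U_0$ is a martingale of variance $O(Y^2)$ plus a process of total variation $O(T/u)=O(Y)$.

Since $d$ is a constant multiple of $Y$, the expected number of intervals between ticks on which $|\Delta U|\ge d/2$ is $O(1)$. On any other such interval, a fall of $\varphi(z_i)$ by at least $d$ forces $\Delta V\ge\varepsilon d/(4K)\ge2B$. So the expected number of downward ticks is at most $O(1)+\mathbb En=O(1)$.

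The value $\varphi(z_i)$ stays in a range of length $O(Y)$, and it moves by between $d$ and $2d$ from one tick to the next. So the expected number of upward ticks is also $O(1)$.

This holds for every arm. Thus the expected number of reports is $O(\sqrt K)$. Moreover $\hat P-\sum_j\bar\pi_j$ is a martingale, with variance at most $O(K)\sqrt K\,\pi_{\max}^2=o(1)$. Hence

$$\mathbb P(\sigma<T)=o(1).\tag{8}$$

**Step 5: the Lundberg bound.** We show that

$$\mathbb EW_{\tau\wedge\sigma}\le\big(1/\sqrt2+2\varepsilon+o(1)\big)Y.\tag{9}$$

Continue $z_i$ along the shadow run until its exit time $\zeta$ from $(-\varepsilon u,z^*)$. The process
$$\tilde W_t=\sum_{s\le t}(w_sx_{s,i}-b_s-h_s)$$
is determined by the shadow run. The difference $\tilde W-W$ is a martingale of variance $O(T)=o(Y^2)$.

Condition on the shadow run. The initial law of $z_i$ is at most $\nu$. By Lemma 6(a,b) and induction, the law of $z_i$ after round $t$, restricted to $\{\zeta>t\}$, is at most $e^{-\theta\tilde W_t}\nu$. By (6), $\nu(-\infty,z^*)\le e^\varepsilon$. Therefore

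$$\mathbb P(\zeta>t\mid\text{shadow run})\le e^{\varepsilon-\theta\tilde W_t}.$$

Apply this at the first time $\tilde W$ reaches a given level, and integrate over the level. One round changes $W$ by $O(1)$, so

$$\mathbb E\max_{t\le\zeta\wedge\tau\wedge\sigma}W_t\le(1+\varepsilon)/\theta+o(Y).\tag{10}$$

It remains to treat the case $\zeta<\tau\wedge\sigma$, in which the surplus is ruined.

In a round that starts with $z_i\le-\varepsilon u/8$, we have $\pi=a/K$ throughout. By Lemma 6(c), the increment of $z_i$ in such a round has conditional mean at least $(a/K)(W_t-W_{t-1})$. Its conditional variance is at most $5a/K$.

Let $\mathcal E$ be the event that $z_i\le-\varepsilon u/4$ initially, or that the martingale part of these increments ever exceeds $\varepsilon u/8$ in absolute value. The exponential initial law and Doob's inequality give $\mathbb P(\mathcal E)\le C_\varepsilon a$.

Outside $\mathcal E$, let $s$ be the last time before ruin at which $z_i>-\varepsilon u/4$. The surplus falls by at least $3\varepsilon u/4$ between $s$ and $\zeta$, and the martingale accounts for at most $\varepsilon u/4$ of this. Hence $W_\zeta\le W_s-\varepsilon Y/(2a)$.

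Between $\zeta$ and $\tau\wedge\sigma$, the process $W$ increases by at most $H$, because $L$ is nondecreasing. So in all cases

$$W_{\tau\wedge\sigma}\le\max_{t\le\zeta\wedge\tau\wedge\sigma}W_t+H\mathbf 1_{\mathcal E}+\Big(H-\frac{\varepsilon Y}{2a}\Big)^+.$$

By (7), the last two terms have mean at most $C_\varepsilon(\kappa^2\sqrt a+\kappa^4a)Y$. Since $a=\kappa^{-6}$, this is at most $\varepsilon Y$ for large $\kappa$. Together with (10), this proves (9).

**Step 6: accounting.** In round $t\le\sigma$, the learner's conditional mean reward is

$$m_t+\varepsilon(x_{t,0}-m_t)+\beta_t+\sum_{j\text{ open}}\pi(z_j)(x_{t,j}-m_t),$$

where $\beta_t$ is the conditional mean of the sign added to the balances, counted as zero if none is added.

The injections total at most $\varepsilon T/u=\varepsilon Y$ in expectation. If $N_b$ arms are promoted by payouts, then
$$\mathbb E\sum_{t\le\sigma}\beta_t\ge z^*\,\mathbb EN_b-\varepsilon Y.$$

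The shift changes $z_j$ by $-\pi(z_j)(b_t+h_t)$, where $\pi$ is evaluated at the start of the round, up to an error $O(\eta)\mathbf 1\{j\text{ tested}\}+O(\eta/K)$. This error has mean $o(\theta)$. By Lemma 6(c), the conditional mean increment of an open surplus is therefore at most

$$\pi(z_j)(x_{t,j}-m_t-h_t)+(1+o(1))\theta/2.$$

The net change of each surplus is at least $-\varepsilon u-O(1)$. It is at least $z^*$ for each of the $N_s$ arms promoted by their surplus. Summing, and using Step 1 for the taxed rounds,

$$\mathbb E\sum_{t\le\sigma}\sum_{j\text{ open}}\pi(z_j)(x_{t,j}-m_t)\ge(1-10\varepsilon)\mathbb EL_\sigma+z^*\,\mathbb EN_s-\big(\tfrac1{\sqrt2}+\varepsilon+o(1)\big)Y.$$

Let $N$ be the size of the pool at time $\sigma$. By Step 4, $z^*\,\mathbb EN\le z^*\,\mathbb E(N_b+N_s)+o(Y)$. Put $S=\mathbb E\sum_{t\le\sigma}(x_{t,i}-x_{t,0})$. Combining the last displays, the expected regret to arm $i$ up to time $\sigma$ is at most

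$$(1-10\varepsilon)\mathbb EW_\sigma+9\varepsilon\,\mathbb ED_\sigma+\varepsilon S-z^*\,\mathbb EN+\big(\tfrac1{\sqrt2}+2\varepsilon+o(1)\big)Y.\tag{11}$$

Put $Q=8\,\mathbb E\sqrt{NT/\varepsilon}$. Since $T=uY$, the AM–GM inequality gives $Q\le z^*\,\mathbb EN+16\varepsilon Y$. Apply Lemma 5 to the guard, and to arms $0$ and $i$ of the pool:

$$S\le8Y/\sqrt\varepsilon,\qquad\mathbb ED_\sigma\le S+Q,\qquad\mathbb EW_\sigma\le\mathbb EW_{\tau\wedge\sigma}+Q.$$

Substitute these bounds and (9) into (11). By (8) and Lemma 5, the rounds after $\sigma$ add only $o(Y)$. We obtain

$$\mathbb E\,\mathrm{Reg}(i)\le\big(\sqrt2+20\varepsilon+80\sqrt\varepsilon+o(1)\big)\sqrt{KT},$$

uniformly over arms $i$ and reward tables. For a fixed table the best arm is deterministic, so the same bound holds for $\mathbb E\,\mathrm{Reg}$. Letting $\varepsilon\to0$ and halving, to return to rewards in $[0,1]$, proves Theorem 3. ∎
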